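\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
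\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A power-saving asymptotic for $K$-groups modulo $5$ of a varying quadratic extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jordan, Klagsbrun, Poonen, Skinner, and Zaytman conjectured the average order of the $p$-torsion in $K_{2n}(\cO_F)$ for quadratic fields $F$, and proved it for $p=3$. We prove it for $p=5$, over an arbitrary number field, with a power-saving error term that is uniform in local conditions. It follows that the average over prime discriminants is bounded.
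\end{abstract}

\maketitle

\section{Introduction}

Davenport and Heilbronn \cite{DH} found the average order of the $3$-torsion in class groups of quadratic fields, and Cohen and Lenstra \cite{CL} predicted the average for every odd prime $p$. Jordan, Klagsbrun, Poonen, Skinner, and Zaytman \cite{JKPSZ} made the corresponding prediction for the $p$-torsion subgroup $K_{2n}(\cO_F)_p$. Their main theorem \cite[Theorem~1.2]{JKPSZ} confirms it for $p=3$. We treat the next prime.

Let $k$ be a number field, and let $F/k$ be a quadratic extension with character $\chi_F$. The $+$ part of $K_{2n}(\cO_F)_5$ is $K_{2n}(\cO_k)_5$, so only the $-$ part varies. For a squarefree ideal $\fa$, a \emph{family of level $\fa$} is the set $\sF$ of all $F$ with prescribed algebras $F\otimes k_v$ for $v\mid 5\fa\infty$. Let $\sF_{<X}$ consist of those whose relative discriminant has norm less than $X$. Let $\omega$ be the mod $5$ cyclotomic character.

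\begin{theorem}\label{T:main}
For each number field $k$ there are $\delta,A>0$ with the following property. Let $n\ge1$, and let $\sF$ be a family of level $\fa$. Let $b$ \textup{(}resp.\ $u$\textup{)} be the number of places $v\mid5$ \textup{(}resp.\ $v\mid\infty$\textup{)} of $k$ on whose decomposition group $\chi_F=\omega^n$ for $F\in\sF$. Then
\[
\sum_{F\in\sF_{<X}}\#K_{2n}(\cO_F)_5^-=(5^b+5^{-u})\,\#\sF_{<X}+O_k\bigl((\Nm\fa)^AX^{1-\delta}\bigr).
\]
\end{theorem}

For $k=\Q$ we obtain the values conjectured in \cite[Section~8.3]{JKPSZ}:

\begin{theorem}\label{T:Q}
The sum of $\#K_{2n}(\cO_F)_5$ over the real \textup{(}resp.\ imaginary\textup{)} quadratic fields with $|d_F|<X$ is $C\cdot3X/\pi^2+O(X^{1-\delta})$, where the average $C$ is given by this table:
\begin{center}
\begin{tabular}{c||c|c}
& \textup{real} & \textup{imaginary}\\ \hline\hline
$n\equiv0\pmod4$ & $43/15$ & $11/3$\\ \hline
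$n\equiv2\pmod4$ & $23/15$ & $7/3$\\ \hline
\textup{$n$ odd} & $2$ & $6/5$
\end{tabular}
\end{center}
\end{theorem}

The error term in Theorem~\ref{T:main} allows us to sieve down to sets of density zero.

\begin{corollary}\label{C:prime}
The average of $\#K_{2n}(\cO_F)_5$ over the quadratic fields with $|d_F|<X$ and $|d_F|$ prime is bounded as $X\to\infty$. Also, for some $r$, infinitely many real quadratic fields with at most $r$ ramified primes satisfy $5\nmid\#K_2(\cO_F)$.
\end{corollary}

\begin{remark}\label{R:class}
Theorem~\ref{T:main} holds for $\Cl(F)_5^-$ too, with the same error term. The constant is $1+5^{-u'}$, where $u'$ is the number of infinite places of $k$ that split in $F$.
\end{remark}

\begin{remark}
We do not obtain the average for $p\ge7$, or the distribution predicted in \cite[Conjecture~1.1]{JKPSZ}. We have not computed $\delta$.
\end{remark}

\subsection{Methods}
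Duality converts $K_{2n}(\cO_F)_5^-$ into a Selmer group for a quadratic twist of $\mu_5$. Its elements correspond to orbits of $\SL_2\times\SL_2$ on certain pairs of $2\times2\times2$ cubes. These pairs are cut out of the cone of pure spinors by four linear equations, which we detect by the circle method. The generating function is the minimal theta function of $E_6$.

Square-root cancellation bounds the minor arcs only by the order of the main term, so two more steps are needed. In Section~\ref{S:walk} a random walk shows that the large values of the theta function on the minor arcs are negligible. In Section~\ref{S:invariance} we show that, up to a power-saving error, the measure of integration is invariant under an extra unipotent group. The theta function has mean zero along that group.

\subsection{Prior work}
For $3$-torsion in class groups, arbitrary base fields were treated in \cite{DW}, and a power saving was first obtained in \cite{BBP}. For $5$-torsion we know of no published asymptotic over a number field. Heath-Brown and Pierce \cite{HP} bounded the sum of $\#\Cl(F)_5$ over imaginary quadratic fields by $X^{5/4+o(1)}$. Browkin \cite{Bro} related $K_2(\cO_F)_5$ to a quadratic class group, and Kimura \cite{Kimura} used this to find $\gg X^{1/2}$ real quadratic fields with $5\mid\#K_2(\cO_F)$.

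Our parametrization builds on Bhargava's cubes \cite{Bha}. The geometry of linear sections of the spinor variety, including their symmetry, is studied in \cite{Kuz,LM}, and we claim no novelty for our section as a variety. Section~\ref{S:walk} adapts the height functions of Eskin, Margulis, and Mozes \cite{EMM1,EMM2}; the use of an avoidance estimate for vectors that fail to contract is also found in \cite{Kim}. Section~\ref{S:invariance} adapts the shearing argument of \cite{EMV,EMMV} to a group that is not semisimple. The equation $y^2-Dz^2=A^5$ is used in Section~\ref{S:average} as in \cite{Sou,HP}.

\subsection{Notation}
Let $\A$ be the adeles of $k$, and fix a nontrivial character $\psi$ of $\A/k$. Let $q_v$ be the norm of a finite place $v$, and $\varpi_v$ a uniformizer. For a group $G$, put $[G]=G(k)\backslash G(\A)$. Adelic measures are Tamagawa measures. The norm $\|\cdot\|$ of an adelic vector or matrix is the product of its normalized local sup norms. Positive constants $c$ (small) and $A$ (large) depend only on $k$ and may change from line to line.

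We fix, in this order, a small absolute constant $\eps>0$, a prime $\fq$ of $k$ with $k_\fq=\Q_q$ and $q$ large, and a large finite set $S$ of places containing those dividing $30\fq\infty$. In particular $\cO_S$ is principal, and $\psi$ and all our fixed algebraic data are unramified outside $S$. The constants in exponents $O(\eps)$ are absolute.

\section{From $K$-theory to Selmer groups}

Put $B_F=\mu_5\otimes\chi_F$. Fix a family $\sF$. For $v\mid5\infty$ the local module $B_F$ does not depend on $F\in\sF$; choose a subgroup $\cL_v\le H^1(k_v,B_F)$. At the other places let $\cL_v$ be the unramified subgroup. Let $\Sel(B_F)$ consist of the classes in $H^1(k,B_F)$ that lie in every $\cL_v$, and put
\[
\kappa=\prod_{v\mid5\infty}\frac{\#\cL_v}{\#H^0(k_v,B_F)}.
\]

\begin{theorem}\label{T:Selmer}
If $\sF$ has level $\fa$, then
\[
\sum_{F\in\sF_{<X}}\#\Sel(B_F)=(1+\kappa)\,\#\sF_{<X}+O_k\bigl((\Nm\fa)^AX^{1-c}\bigr).
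\]
\end{theorem}

The later sections prove this. Here we deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $B=\F_5(n+1)\otimes\chi_F$, with Cartier dual $B^*=\F_5(-n)\otimes\chi_F$. Discard the $O(1)$ fields for which one of these is trivial. Define $\Sel(B)$ with no condition at $v\mid5$, and $\Sel(B^*)$ with the zero condition there. By \cite[Corollary~71]{Wei},
\[
K_{2n}(\cO_F)/5\simeq H^2(\cO_F[1/5],\F_5(n+1)).
\]
The $-$ part of the Poitou--Tate sequence over $F$ gives $\#K_{2n}(\cO_F)_5^-=5^b\,\#\Sel(B^*)$. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} and the local Euler characteristic formula give
\[
\frac{\#\Sel(B)}{\#\Sel(B^*)}=\prod_{v\mid5\infty}\frac{\#H^1(k_v,B)}{\#H^0(k_v,B)}=\frac{5^{[k:\Q]+b}}{5^{[k:\Q]-u}}=5^{b+u}.
\]

Now $\omega^2$ is the character of $k(\sqrt5)/k$. Twisting by it carries $\sF$ to another family of level $\fa$, apart from at most one field, and multiplies discriminant norms by a constant. If $n$ is even, then $B=B_{F'}$ with $\chi_{F'}=\omega^n\chi_F$, and $\kappa=5^{b+u}$. If $n$ is odd, then $B^*=B_{F'}$ with $\chi_{F'}=\omega^{-n-1}\chi_F$, and $\kappa=5^{-b-u}$. In both cases Theorem~\ref{T:Selmer} gives the constant $5^b+5^{-u}$.
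\end{proof}

For Remark~\ref{R:class}, take the conditions on $B_F$ dual to the unramified conditions on $\F_5\otimes\chi_F$. Then $\kappa=5^{u'}$ and $\#\Sel(B_F)=\kappa\,\#\Cl(F)_5^-$.

\begin{proof}[Proof of Theorem~\ref{T:Q} and Corollary~\ref{C:prime}]
Since $5$ is regular, $K_{2n}(\Z)_5=0$ \cite[Section~5]{JKPSZ}. We have $u=1$ if $(-1)^nd_F>0$, and $u=0$ otherwise. If $n$ is odd, then $b=0$. If $n\equiv0\pmod 4$, then $b=1$ exactly when $d_F\in\Q_5^{\times2}$, which has density $5/12$. If $n\equiv2\pmod4$, then $b=1$ exactly when $5d_F\in\Q_5^{\times2}$, which has density $1/12$. This gives the table.

Weight each discriminant prime to $5$ by $\#K_{2n}(\cO_F)_5$. By Theorem~\ref{T:main}, the multiples of a squarefree $a$ prime to $5$ carry the proportion $\prod_{\ell\mid a}(\ell+1)^{-1}$ of the total weight, with error $O(a^AX^{1-\delta})$. This is a sieve problem of dimension one and level $X^c$, so the fundamental lemma \cite[Chapter~6]{FI} applies. It bounds the total weight of the primes by $O(X/\log X)$. It also shows, for $r$ and then $X$ large, that $\#K_2(\cO_F)_5$ has average less than $3$ over the positive discriminants below $X$ with no prime factor below $X^{1/r}$.
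\end{proof}

\section{From Selmer groups to pairs of cubes}

\subsection{A section of the spinor cone}
Let $G$ be the split adjoint group of type $E_6$, with simple roots $\alpha_i$ and fundamental weights $\omega_i$ numbered as in Bourbaki. The cocharacter $\tau=\omega_1^\vee$ gives a grading $\fg=\bar\fn\oplus\fm\oplus\fn$ in degrees $-1,0,1$. Let $MN$ be the corresponding parabolic, and identify $N$ with $\fn$. The derived group of $M$ is $M'=\mathrm{Spin}_{10}$, and $\fn$ is a half-spin representation. Let $\ft$ be the center of $\fm$. Let $\gamma\colon\fn\to V_{10}$ be the equivariant quadratic map to the vector representation; its zeros are the pure spinors.

The group $M$ acts on $\fn^*$ on the right. The nonzero pure spinors in $\fn^*$ form one $M'$-orbit $\Omega$, with stabilizer $\SL_5\ltimes\mathbb G_a^{10}$. It has dimension $11$, and its invariant volume form is homogeneous of degree $8$.

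Under $\SL_4\times\SL_2\times\SL_2\to M'$, an element of $\fn^*$ consists of two vectors in $k^4$ and two in its dual. It is pure when the two pairs annihilate each other and have matching Pl\"ucker vectors. Writing $k^4=k^2\otimes k^2$, we view $x\in\fn^*$ as a pair $(x_1,x_2)$ of trilinear forms on $k^2$. In suitable bases the equations of $\Omega$ become
\begin{equation}\label{E:spinor}
\begin{gathered}
\det x_1(\xi,\cdot,\cdot)=-\det x_2(\xi,\cdot,\cdot),\qquad
-\det x_1(\cdot,\eta,\cdot)=-\det x_2(\cdot,\eta,\cdot),\\
\langle x_1(\cdot,\cdot,\xi),x_2(\cdot,\cdot,\eta)\rangle=0
\end{gathered}
\end{equation}
for all $\xi,\eta$, where the last pairing is the polarized determinant. Call the two quadratic forms in the first line $Q_1(\xi)$ and $Q_2(\eta)$. They have a common discriminant $4D(x)$.

Embed $H=\SL_2\times\SL_2$ in $M'$ so that $(h_1,h_2)$ acts on the arguments of $x_1$ by $(h_1,h_2,h_1)$ and on those of $x_2$ by $(h_1,h_2,h_2)$. Let $U\subset\fn$ be the annihilator of the pairs with $x_1$ symmetric in arguments $1,3$ and $x_2$ symmetric in arguments $2,3$. Denoting representations of $H$ by their dimensions, we have
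\[
\fn=U\oplus\fn_1\oplus\fn_2,\qquad U=U_1\oplus U_2=(2,1)\oplus(1,2),\qquad\fn_1=(3,2),\qquad\fn_2=(2,3).
\]
Put $\cV=\Omega\cap U^\perp$ and $L=H\ltimes U$.

\begin{lemma}\label{L:U}\hfill
\begin{enumerate}
\item[(a)] The map $\gamma$ induces an isomorphism $\Sym^2U\to V_{10}$.
\item[(b)] The restriction map $\Omega\to U^*$ is smooth.
\item[(c)] We have $\fg^H=\ft$, and the stabilizer of $U$ in $\fm$ is $\fh\oplus\ft$.
\item[(d)] If $0\ne w\in\bar\fn$, then $[U,w]\not\subset\fh\oplus\ft$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Identify $\fn$ too with pairs of trilinear forms. The components of $\gamma$ are as in \eqref{E:spinor}, up to a nonzero constant in each term. An element of $U$ has the form $\bigl(\det(\xi,\xi')\ell(\eta),\ \ell'(\xi)\det(\eta,\eta')\bigr)$ with $\ell,\ell'$ linear. On it the three components are nonzero multiples of $\ell'(\xi)^2$, $\ell(\eta)^2$, and $\ell'(\xi)\ell(\eta)$.

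(b) Every conormal vector to $\Omega$ is a pure spinor, by the self-duality of the spinor variety. By (a), no nonzero element of $U$ is pure.

(c) Since $V_{10}=(3,1)\oplus(1,3)\oplus(2,2)$, the group $H$ has no invariants in $\mathfrak{so}_{10}$. By (a), the stabilizer of $U$ in $\mathfrak{so}_{10}$ embeds in $\mathfrak{gl}(U)$. If it is larger than $\fh$, it contains a copy of $(2,2)$ in $\Hom(U_1,U_2)\oplus\Hom(U_2,U_1)$. A nonzero element of $\Hom(U_1,U_2)$ kills the nondegenerate subspace $\Sym^2U_2$ of $V_{10}$, yet its image meets that subspace, so it is not skew-adjoint. The same goes for $\Hom(U_2,U_1)$. Any other copy spans $\mathfrak{sp}_4$ together with $\fh$. This algebra would act on the $12$-dimensional space $\fn/U$ with highest weight $2e_1+e_2$, but the irreducible representation of that weight has dimension $16$.

(d) The $w$ with $[U,w]\subset\fh\oplus\ft$ form an $H$-module, so we may assume that $w$ is an eigenvector for the center of $H$. As $U_1$ and $U_2$ have different central characters, one of them kills $w$. A spinor that is not pure is conjugate to a sum of root vectors for two orthogonal roots $\beta_1,\beta_2$. The coweight $\beta_1^\vee+\beta_2^\vee$ has only the weights $-1,-2$ on $\bar\fn$. By $\mathfrak{sl}_2$-theory, such a spinor acts injectively on $\bar\fn$. So $w=0$.
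\end{proof}

\subsection{Orbits}
Let $k'$ be $k$ or a completion, and let $D\in k'^\times$. Identify $E=k'[\sqrt D]$ with $k'^2$ through the basis $1,\sqrt D$, and put $\im(a+b\sqrt D)=b$. Let $T$ be the norm one torus and $B_D=T[5]=\mu_5\otimes\chi_E$. Since $2$ kills $H^1(k',T)$, we have $H^1(k',B_D)=T(k')/5$. For $\beta\in T(k')$ put
\[
x_{D,\beta}=\bigl(\im(\xi\bar\eta\xi'),\ \im(\beta\xi\eta\eta')\bigr).
\]
This is a point of $\cV$ at which $Q_1$ and $Q_2$ are both the norm form.

\begin{lemma}\label{L:orbits}
The map $\beta\mapsto x_{D,\beta}$ is a bijection from $H^1(k',B_D)$ to the set of $H(k')$-orbits on $\{x\in\cV(k'):D(x)=D\}$. The stabilizers are isomorphic to $B_D$.
\end{lemma}

\begin{proof}
Over an algebraic closure we may move $Q_1$ and $Q_2$ to the norm form. A cube of nonzero discriminant is a sum of two decomposable tensors, built from the linear factors of its quadratic forms. So $x_1$ is $\im(\alpha\xi\bar\eta\xi')$ or $\im(\alpha\xi\eta\xi')$, and $x_2$ is $\im(\beta\xi\eta\eta')$ or $\im(\beta\bar\xi\eta\eta')$. The signs in \eqref{E:spinor} force the first option in both cases, and force $\alpha,\beta\in T$. The element $(t_1,t_2)\in T^2$ multiplies $(\alpha,\beta)$ by $(t_1^2t_2^{-1},t_1t_2^2)$. This isogeny has kernel $B_D$. Thus there is one geometric orbit, with stabilizer $B_D$. Now use $H^1(k',H)=1$.
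\end{proof}

By Lemma~\ref{L:U}(b), $\cV$ is smooth and irreducible of dimension $7$, with an $H$-invariant volume form of degree $8-4=4$. Its ratio to $dD\,dh$ is invariant of degree $0$, hence constant. Scale $dh$ so that the constant is $1$. Then
\begin{equation}\label{E:mass}
\int_{\cV(k_v)}\phi=\int_{k_v}\frac1{\#B_D(k_v)}\sum_{\beta\in H^1(k_v,B_D)}\ \int_{H(k_v)}\phi(x_{D,\beta}h)\,dh\,dD.
\end{equation}
For $v\notin S$ define
\[
\phi_v(x)=\sum_{e\ge0}q_v^{2e}\,\mathbf 1\bigl[x\in\varpi_v^e\fn^*(\cO_v)\bigr],\qquad
O_v(D,\beta)=\frac{1}{\vol H(\cO_v)}\int_{H(k_v)}\phi_v(x_{D,\beta}h)\,dh.
\]

\begin{lemma}\label{L:local}
Let $v\notin S$, $0\ne D\in\cO_v$, and $m=\lfloor v(D)/2\rfloor$. If $m=0$, then $O_v(D,\beta)$ is $1$ for unramified $\beta$ and $0$ otherwise. If $m=1$, it is $O(1)$. If $m\ge2$, it is $O(m^3q_v^m)$.
\end{lemma}

\begin{proof}
The lattices $I_i=h_i\cO_v^2$ are self-dual for $\im(\bar\xi\xi')$, and $x_{D,\beta}h$ is integral exactly when
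\[
I_1^2\subset I_2\qquad\text{and}\qquad\beta I_2^2\subset\bar I_1.
\]
Then the norm form is integral on $I_i$, so $I_i$ is stable under $\sqrt D$. Hence $I_1=\lambda R_j$, where $R_j=\cO_v+\varpi_v^j\cO_E$, $j\le m$, and $v(\Nm\lambda)=m-j$.

If $j=m$, comparing covolumes turns the conditions into $I_2=I_1^2$ and $\beta\lambda^5\in R_m^\times$. For $m=0$ there is one solution if $\beta$ is unramified, and none otherwise. For $j=m=1$ there are at most $\#(E^\times/R_1^\times)_5\le5$.

In general $\beta\lambda^4\in\bar\lambda\cO_E$, which leaves $O(m+1)$ choices of $\lambda\cO_E$. Each gives at most $2q_v^j$ lattices $I_1$. Then $I_2$ contains $I_1^2$ with index $q_v^{m-j}$, leaving at most $2q_v^{m-j}$ choices. So there are $O((m+1)^2q_v^m)$ pairs. If $m=1$ and $j=0$, then $I_2$ must be an $\cO_E$-ideal too, since otherwise $\bar I_1=\beta I_2^2$ would not be one. This leaves $O(1)$ pairs. Finally, the term of $\phi_v$ with index $e$ is $q_v^{2e}$ times the same count with $m-2e$ in place of $m$.
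\end{proof}

\section{The theta function of $E_6$}

\subsection{Heights}
Let $V_1,\dots,V_6$ be the fundamental representations of the simply connected cover of $G$, and let $C_i\subset V_i$ be the orbit of the highest weight vectors. An element of $G(k_v)$ lifts to the cover over $\bar k_v$ up to a cube root of unity, so $\|g^{-1}\bv\|$ makes sense for $g\in G(\A)$ and $\bv\in V_i(k)$. Each $V_i$ is graded by $\tau$, with degrees in $\frac13\Z$. In particular
\[
V_6=k\bv_0\oplus\fn\oplus V_{10}\quad\text{in degrees }-\tfrac43,-\tfrac13,\tfrac23,\qquad\exp(y)\bv_0=(1,y,\gamma(y)).
\]
Put
\[
(\sigma_i)=(3,2,\tfrac32,1,\tfrac32,3),\qquad(\rho_i)=(8,11,15,21,15,8),\qquad\frac1{s_i}=\frac{1-\eps}{\sigma_i}+\frac{\eps\rho_i}{24}.
\]
Then $s_1=s_6=3$, and $\sigma_i<s_i=\sigma_i+O(\eps)$ for the other $i$. Also $2/s_i>\sum_{j\sim i}1/s_j$, where $\sim$ is adjacency in the Dynkin diagram. Define
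\[
\hgt(\bv,g)=\|g^{-1}\bv\|^{-s_i}\quad(\bv\in V_i(k)),\qquad f(g)=\max_i\max_{\bv\in C_i(k)}\hgt(\bv,g).
\]
By reduction theory, each point of $[G]$ is a bounded distance from some $a$ in the positive chamber. The product formula then shows that $f\asymp\max_ia^{s_i\omega_i}$, and that $\hgt(\bv,\cdot)\ll f$ for every nonzero $\bv\in V_i(k)$. In particular $f$ is proper. Moreover $f(gg')\ll\|g'\|^Af(g)$.

\begin{lemma}\label{L:six}
Fix a compact set in $G(\A)$. For each $g$ there are $\bv_i\in C_i(k)$ such that $f(gg')\le O(1)+\max_i\hgt(\bv_i,gg')$ for all $g'$ in that set.
\end{lemma}

\begin{proof}
We may take $g$ near $a$ as above. Let $\bv_i$ be the highest weight vector. A vector $\bv\in C_i(k)$ not proportional to it has a component of weight at most $\omega_i-\alpha_i=\sum_{j\sim i}\omega_j-\omega_i$. If $\hgt(\bv,gg')=f(gg')$, then both $a^{\omega_i}$ and $a^{\omega_i-\alpha_i}$ are $\gg f(g)^{1/s_i}$. Multiplying gives $f(g)^{2/s_i}\ll\prod_{j\sim i}f(g)^{1/s_j}$, so $f(g)\ll1$.
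\end{proof}

\subsection{Fourier expansion}
Let $\theta_0$ be the value at $s=3$ of the Eisenstein series $\sum_{\bv\in C_1(k)/k^\times}\|g^{-1}\bv\|^{-s}$. In Langlands' formula for its constant term along the Borel subgroup, an inverted root of height $j$ contributes $\zeta^*_k(s-j)/\zeta^*_k(s-j+1)$, with $\zeta_k^*$ the completed zeta function. At $s=3$ this has a pole for $j=2$, the value $-1$ for $j=3$, and a zero for $j=4$. So seven of the $27$ terms survive, and the two poles cancel. The unnormalized exponents are
\begin{equation}\label{E:exponents}
3\omega_1,\quad2\omega_3-\omega_1,\quad\omega_4,\quad2\omega_2,\quad2\omega_5-\omega_6,\quad3\omega_6,
\end{equation}
and only $\omega_4$ carries a logarithm. On a Siegel set, an automorphic form concentrated on the Borel subgroup is bounded by the sum of its exponential terms \cite[I.4.1]{MW}. On the positive chamber $2\omega_3-\omega_1\le\frac32\omega_3$ and $2\omega_5-\omega_6\le\frac32\omega_5$. Hence $\theta_0$ and its derivatives are $O(f)$. In particular $\theta_0$ is square-integrable.

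The local components of $\theta_0$ are the minimal representations $\Pi_v$, since its Satake parameter is the subregular one (see \cite{GRS,GMV}). We need the following facts for $v\notin S$, from \cite[Theorem~1.1]{MS} and \cite{SW}. For $x\ne0$, the space of $(N,\psi(\langle x,\cdot\rangle))$-equivariant functionals on $\Pi_v$ has dimension $1$ if $x\in\Omega(k_v)$, and $0$ otherwise. These functionals realize $\Pi_v$ in functions on $\Omega(k_v)$, where $m\in M(k_v)$ sends $\phi$ to $|\det_\fn m|^{1/4}\phi(\,\cdot\,m)$. The spherical vector is $\phi_v$.

Let $\Omega^\circ\subset\Omega$ be the set of $x$ that are nonzero on both $\fn_1$ and $\fn_2$. It contains the points of $\cV$ with $D\ne0$. A \emph{test function} is a product
\[
\phi=\phi_S\prod_{v\notin S}\lambda_v\phi_v
\]
of the following kind. The function $\phi_S$ is smooth, of a fixed level at the finite places, and supported in a fixed compact subset of $\Omega^\circ(k_S)$. For some ideal $\fb$ of $\cO_S$, each $\lambda_v$ is a function of $x\bmod\fb\cO_v$ bounded by $1$, and $\lambda_v=1$ for $v\nmid\fb$. Put $\cN=(1+\|\phi_S\|_{C^r})\Nm\fb$, with $r$ fixed and large.

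\begin{proposition}\label{P:theta}
For each test function $\phi$ there is a measure $\nu$ on $G(\A)$ such that $\theta=\int\theta_0(\,\cdot\,g)\,d\nu(g)$ satisfies
\begin{equation}\label{E:Fourier}
\theta(ym)=\theta_N(m)+|{\det}_\fn m|^{1/4}\sum_{x\in\Omega(k)}\phi(xm)\,\psi(\langle x,y\rangle)
\end{equation}
for $y\in N(\A)$ and $m\in M(\A)$, where $\theta_N$ is the constant term. Any given power of $\|g\|$ has $|\nu|$-integral $O(\cN^A)$ if $r$ is large enough. For a fixed $l$, the right average of $\theta$ over $q^{-l}\fn_i(\Z_q)\subset N(k_\fq)$ is zero for both $i=1$ and $i=2$.
\end{proposition}

\begin{proof}
By the local facts, the Fourier coefficient of $\theta_0$ at $x\ne0$ vanishes unless $x\in\Omega(k)$, and then it factors outside $S$. Restrict it to $M(\A)$ and divide by $|\det_\fn|^{1/4}$. The result is left invariant under the points of the stabilizer of $x$ over $k$ and over the adeles away from $S$. This stabilizer is connected and split, so weak approximation gives invariance under all its adelic points. Thus $\theta_0$ satisfies \eqref{E:Fourier} with all $\lambda_v=1$ and some smooth $\phi_S^0$ in place of $\phi_S$. We have $\phi_S^0\ne0$, since otherwise $\theta_0$ would be invariant under all rational conjugates of $N(\A)$.

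Right translation by $m\in M(k_S)$ replaces $\phi_S^0$ by a multiple of $\phi_S^0(\,\cdot\,m)$. Right translation by $y\in N(\A)$ multiplies the coefficient function by $\psi(\langle\cdot,y\rangle)$. Using a partition of unity, write $\phi_S=\sum_j\varrho_j\,\phi_S^0(\,\cdot\,m_j)$. Here $\varrho_j\in C_c^\infty(\fn^*(k_S))$ is supported where $x_\fq$ is nonzero on both $\fn_i$. Translate $\theta_0$ by $m_j$, convolve on $N$ with the Fourier transforms of $\varrho_j$ and of the $\lambda_v$, and sum over $j$. This gives $\theta$ and the bound on $\nu$. A further average over $q^{-l}\fn_i(\Z_q)$ restricts $\varrho_j$ to the set where $x_\fq$ is very small on $\fn_i$, and so gives zero for large $l$.
\end{proof}

In particular $\theta$ and its first derivatives are $O(\cN^Af)$.

\subsection{The major arcs}
Let $P$ be large. Unless stated otherwise, $t$ is the idele equal to $P^{-1/[k:\Q]}$ at the infinite places and to $1$ elsewhere. For $y\in U(\A)$ put
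\[
\widehat\phi(y)=\int_{\Omega(\A)}\phi(x)\psi(\langle x,y\rangle)\,dx,\qquad\langle y\rangle=\prod_v\max(1,\|y\|_v).
\]
The function $\langle y\rangle^{-s}$ is integrable on $U(\A)$ for $s>5$. By Lemma~\ref{L:U}(a), $\hgt(\bv_0,y)\asymp\langle y\rangle^{-6}$.

\begin{lemma}\label{L:major}
For $m\in M'(\A)$ and $y\in U(\A)$,
\[
P^{-4}\theta(m\tau(t)y)=\widehat\phi(y)+O\bigl(P^{-1}(\cN\|m\|\langle y\rangle)^A\bigr).
\]
Moreover $\widehat\phi(y)\ll\cN^A\langle y\rangle^{-6}$ and $\int_{U(\A)}\widehat\phi=\int_{\cV(\A)}\phi$.
\end{lemma}

\begin{proof}
The long Weyl element carries $\tau(t)$ to $\omega_6^\vee(t^{-1})$. So if $\|g\|$ is at most a small power of $P$, then $\tau(t)g$ is deep in the cusp of the maximal parabolic attached to $\alpha_6$. There $\theta_0$ differs by $O(1)$ from its constant term along that parabolic \cite[I.2.10]{MW}. The exponent $3\omega_6$ takes the value $4$ on $\omega_6^\vee$, and the others in \eqref{E:exponents} take the value $2$. Hence, for a constant $c_0$,
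\[
\theta_0(\tau(t)g)=c_0P^4\hgt(\bv_0,g)+O(P^3\|g\|^A).
\]
For larger $\|g\|$ this holds trivially. Integrating against $\nu$ gives the first two assertions with $\Psi(y)=c_0\int\hgt(\bv_0,yg)\,d\nu(g)$ in place of $\widehat\phi(y)$.

To identify $\Psi$, use \eqref{E:Fourier}. It shows that $P^{-8}\sum_x\phi(txm)\psi(\langle txm,y\rangle)$ tends to $\Psi(y)$ for each $m$. This sum has integral $\widehat\phi(y)$ over $[M']$, because $M'$ and $\SL_5\ltimes\mathbb G_a^{10}$ have Tamagawa number $1$. It is $\ll_{\phi,y}\sup_{y'\in N(\A)}f(y'm)$, since $f(g\tau(t))\ll P^4f(g)$. Now $s_i\omega_i\le6\omega_1$ on the positive chamber, and $N$ fixes the lowest nonzero graded component of any vector. So the supremum is $O(\ell(m)^{-6})$, where $\ell(m)$ is the least value of $\|m^{-1}\bv\|$ for $0\ne\bv\in V_1(k)$. Under $M'$ we have $V_1=1\oplus16\oplus10$, and on a Siegel set one sees that $\ell^{-s}$ is integrable for $s<8$. Dominated convergence gives $\Psi=\widehat\phi$.

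Finally, $\widehat\phi$ is the Fourier transform of the pushforward of $\phi\,dx$ to $U^*(\A)$. By Lemma~\ref{L:U}(b), each local pushforward has a continuous density, whose value at $0$ is the integral over $\cV$. (For $v\notin S$, the points of content $\varpi_v^e$ contribute $O(q_v^{2e-4e})$ to the density.) Apply Fourier inversion.
\end{proof}

\section{Large values of the height}\label{S:walk}

For $h\in[H]$ let $T_i=\min_{0\ne\xi\in k^2}\|h_i^{-1}\xi\|$, and let $T_-\le T_+$ be $T_1,T_2$ in increasing order. Then $T_i\ll1$, and the set $\{T_i\le T\}$ has measure $O(T^2)$. Put
\[
\cH(P)=\{h\in[H]:T_-^7T_+^2\ge P^{-1-\eps}\}.
\]
Its complement has measure $O(P^{-2/9})$. In this section and the next, $t$ is any idele of norm $1/P$. Let $\mu_t$ be the probability measure on $[L]\tau(t)$, and $\mu_t'$ its restriction to the points $uh\tau(t)$ with $h\in\cH(P)$.

Call the vectors in $k^\times U(k)\bv_0$ \emph{exceptional}, and put $f^\ex(g)=\sum_{u\in U(k)}\hgt(\exp(u)\bv_0,g)$. Unfolding gives, for each $h$,
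\begin{equation}\label{E:unfold}
\int_{[U]}f^\ex(uh\tau(t))\,du=\int_{U(\A)}\hgt(\bv_0,y)\,dy<\infty.
\end{equation}
The goal of this section is to show that only exceptional vectors contribute much to the large values of $f$.

\begin{proposition}\label{P:tail}
For $1\le R\le P$, we have $\int\bigl(f-R(1+f^\ex)\bigr)_+\,d\mu_t'\ll R^{-c}$. In particular $\int f\,d\mu_t'\ll1$.
\end{proposition}

\subsection{A rank inequality}

\begin{lemma}\label{L:rank}
Let $\bv\in C_i(\bar k)$ be homogeneous of degree $w$, and not a multiple of $\bv_0$. Let $r$ be the rank of the linear map $U\to V_i$, $u\mapsto u\bv$. Then $r+\sigma_iw\ge1$.
\end{lemma}

\begin{proof}
Conjugating $\bv$ and $U$ by $M$, we may assume that $\bv$ has weight $\lambda$ in the Weyl orbit of $\omega_i$. Put $W=\sigma_iw\in\frac12\Z$, and let $\Lambda\in\mathbb R^5$ be the restriction of $\sigma_i\lambda$ to $M'$. Then
\[
|\Lambda|^2+\tfrac34W^2=\sigma_i^2|\omega_i|^2\in\{6,\tfrac{15}2,8,12\}.
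\]
A root vector of $\fn$ with $M'$-weight $\beta$ kills $\bv$ exactly when $\Lambda\cdot\beta\ge-\frac34W$, and these root vectors span the annihilator of $\bv$ in $\fn$. Let $d=4-r$. By Lemma~\ref{L:U}(a), at least $d(d+1)/2$ of the ten numbers $\pm\Lambda_j$ are $\ge-\frac32W$. We check that $W\ge d-3$.

If $d=0$, inspecting the lowest degrees of the $V_i$ gives $W\ge-\frac52$. If $d=1$ and $W<0$, then $3W^2\le12$, so $W\ge-2$. If $d=2$ and $W<0$, then $\frac{15}2W^2\le12$, so $W\ge-1$. If $d=3$, then $W\ge0$, as six of the numbers cannot be positive. If $d=4$, then all $|\Lambda_j|\le\frac32W$, so $12W^2\ge6$ and $W\ge1$.
\end{proof}

Since $q$ is large, Lemmas \ref{L:U} and \ref{L:rank} remain true over $\overline\F_q$.

\subsection{A random walk}
Choose $J$ with $q^J\asymp P$. Up to $k^\times$ and a bounded idele, $t$ equals $q^J\in k_\fq^\times$, so it suffices to prove Proposition~\ref{P:tail} for that $t$. Let $g_0=u_0h$ be uniformly random in $[L]$ subject to $h\in\cH(P)$. Put
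\[
g_{j+1}=g_ju_{j+1}\tau(q),
\]
where the last two factors are in $G(k_\fq)$ and $u_1,u_2,\dots$ are independent and uniform in $U(\Z_q)$. The law of $g_J$ is proportional to $\mu_t'$. Write $f_j=f(g_j)$ and $f_j^\ex=f^\ex(g_j)$.

The weights $(a,b)$ of $H$ on $V_1$ and $V_6$ satisfy $|a|,|b|\le2$ and $|a|+|b|\le3$. On $V_2=\fg$ the bounds are $3$ and $4$. The other $V_i$ are exterior powers of $V_1$ or $V_6$. Passing to lowest graded components, we find
\begin{equation}\label{E:start}
\sup_{y\in N(\A)}f(yh)\ll(T_-^6T_+^3)^{-1-O(\eps)}.
\end{equation}
On $\cH(P)$ we have $T_-^6T_+^3\ge P^{-1-\eps}$. Put $a_0=\frac23+\eps$. Summing \eqref{E:start} over dyadic ranges of $T_\pm$ gives
\[
\E f_0^{a_0}\ll P^{2/7+O(\eps)},\qquad\E f_0\ll P^{4/7+O(\eps)}.
\]

Suppose that $\bv\in C_6(k)$ has a nonzero component in degree $-\frac43$. Then at $\fq$ the vector $g_j^{-1}\bv$ is proportional to $\exp(y_j)\bv_0$ for some $y_j=y_j(\bv)\in\fn(\Q_q)$, and
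\begin{equation}\label{E:digits}
y_j=u_{j+1}+qy_{j+1}.
\end{equation}
Call $\bv$ \emph{critical at time $j$} if $y_j\in\fn(\Z_q)$. Then it was critical at all earlier times, and each step multiplied its height by $q^4$. Let $z_j$ be the largest height of a nonexceptional vector critical at time $j$, or $0$ if there is none.

\begin{lemma}\label{L:step}
There are random variables $0\le\vartheta_{j+1}\ll1$ with $\E(\vartheta_{j+1}\mid g_j)\le q^{-1+O(\eps)}$ such that
\begin{equation}\label{E:step}
f_{j+1}\le O(1)+\vartheta_{j+1}f_j+f^\ex_{j+1}+z_{j+1}.
\end{equation}
For $j\le J$ we also have
\begin{equation}\label{E:moments}
\E f_j^{a_0}\ll1+P^{2/7+O(\eps)}q^{-2j/3},\qquad\E f_j\ll P^{4/7+O(\eps)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $g_j$ and $\bv\in C_i(k)$. Scale $g_j^{-1}\bv$ to be primitive at $\fq$, and let $\bar\bv$ be its reduction. Let $Z_w$ be the set of $u\in U_{\F_q}$ for which the top nonzero component of $\exp(-u)\bar\bv$ has degree $w$. If $u_{j+1}$ reduces into $Z_w$, the height of $\bv$ is multiplied by at most $q^{-s_iw}$.

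The top component lies in $C_i$, and it is killed by the tangent space of $Z_w$ at $u$. By Lemma~\ref{L:rank}, $Z_w$ therefore has codimension at least $1-\sigma_iw$, unless $i=6$ and $w=-\frac43$. Its degree is bounded absolutely. The excluded case is the event that $\bv$ is critical at time $j+1$, which has probability at most $q^{-4}$.

So for $0<a\le1$, the expected factor by which $\hgt(\bv,\cdot)^a$ changes is at most $q^{4a-4}$ from the critical event plus $C_0q^{-a+O(\eps)}$ from its complement. Here $C_0$ is absolute, so we may assume $q^\eps\ge12C_0$. Apply this to the six vectors of Lemma~\ref{L:six}. We get \eqref{E:step}, together with
\[
\E f_{j+1}^{a_0}\le q^{-2/3+O(\eps)}\E f_j^{a_0}+O(1),\qquad\E f_{j+1}\le q^\eps\,\E f_j+O(1).
\]
Iterating gives \eqref{E:moments}.
\end{proof}

In particular $\E f_j^{a_0}\ll1$ for $0.44J\le j\le J$.

\subsection{Critical vectors}
Let $b_r(j)$ be the number of classes in $U(\Z/q^r)\subset\fn(\Z/q^r)$ of the form $y_j(\bv)\bmod q^r$, with $\bv$ critical at time $j$ and $\hgt(\bv,g_j)\ge1$. By \eqref{E:digits}, for $r\le j$,
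\begin{equation}\label{E:union}
\Prob(z_j\ge q^{4r})\le q^{-4r}\,\E b_r(j-r).
\end{equation}

\begin{lemma}\label{L:critical}
We have $b_r(j)\ll f_j^{2/3}$. If $r\le J$ and $0.46J\le j\le J$, then $\E b_r(j)\ll q^{-cr}$.
\end{lemma}

\begin{proof}
There is an equivariant product $\Sym^2V_6\to V_1$, under which $\bv_0$ and $\exp(y)\bv_0$ have product $\gamma(y)$. Suppose that $\bv,\bv'$ give different classes, and let $y=y_j(\bv)-y_j(\bv')$. The leading digit of $y$ is a nonzero element of $U(\F_q)$, so $\gamma(y)\ne0$. Thus the product of $\bv$ and $\bv'$ is nonzero, and its norm at time $j$ is $O(\|y\|_\fq^2)$. Hence $\|y\|_\fq\gg f_j^{-1/6}$. As $\dim U=4$, this gives the first bound.

By H\"older's inequality, it remains to prove that $\Prob(b_r(j)>0)\ll q^{-cr}$. Let $m=\lfloor r/500\rfloor$. Call $\bv$ \emph{close} if $\|g_{j-m}^{-1}\bv\|\le q^{4m/3}$ and $y_{j-m}(\bv)\in U(\Z_q)+q^r\fn(\Z_q)$. Every vector counted by $b_r(j)$ is close. Let $\pi$ be the proportion of the classes in $U(\Z/q^m)$ represented by $y_{j-m}(\bv)$ with $\bv$ close. Given the walk up to time $j-m$, the probability that $b_r(j)>0$ is at most $\pi$.

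For $y\in U(\Z_q)$, the vector $(1,y,\gamma(y))$ lies in a fixed primitive sublattice of rank $15$, and its coordinates there are the monomials of degree at most $2$. A primitive polynomial of degree at most $2$ in four variables vanishes on a proportion at most $C'q^{-m/8}$ of $(\Z/q^m)^4$, for a constant $C'$ \cite{KT}.

Suppose that $\pi>C'q^{-m/8}$. Choose close vectors $\bv_1,\dots,\bv_{15}$ one at a time, as follows. Let $y^{(i)}\in U(\Z_q)$ be congruent to $y_{j-m}(\bv_i)$ modulo $q^r$. Take a primitive polynomial of degree at most $2$ vanishing at the earlier $y^{(i)}$, and choose the next vector so that this polynomial is nonzero modulo $q^m$. The wedge of the vectors $\exp(y^{(i)})\bv_0$ then has norm at least $q^{-15m}>q^{-r}$. So the $\bv_i$ are linearly independent.

Now go back $6m$ more steps. Each $\bv_i$ has norm at most $q^{28m/3}$ at time $j-7m$. Also $y_{j-7m}(\bv_i)\equiv u+q^{6m}y^{(i)}\pmod{q^r}$, with the same $u\in U(\Z_q)$ for all $i$. The four linear and ten quadratic monomials make the wedge smaller at $\fq$ by a factor $q^{-24\cdot6m}$. Hence $\bv_1\wedge\dots\wedge\bv_{15}$ has norm $O(q^{140m-144m})$ at that time. By Minkowski's theorem, $f_{j-7m}\gg q^{4m/5}$. Since $j-7m\ge0.44J$, this has probability $O(q^{-m/2})$. Thus $\E\pi\ll q^{-m/8}$.
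\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tail}]
A nonexceptional critical vector has nonzero image in the quotient $\fn/U$ of the degree $-\frac13$ part, and $U$ does not change this image. Its norm at time $j$ is therefore $\gg q^{-j/3}T_-^2T_+$. So $z_j\ll q^jP^{1+\eps}$, and the probability in \eqref{E:union} vanishes unless
\[
j-r\ge(3j-J)/4-O(\eps J).
\]
The right side is positive for $j\ge0.35J$, and at least $0.46J$ for $j\ge0.95J$.

For $0.35J\le j\le J$, combining \eqref{E:moments}, \eqref{E:union}, and the first part of Lemma~\ref{L:critical} gives
\[
\E z_j\ll P^{O(\eps)}\bigl(1+P^{19/42}q^{-j/2}\bigr).
\]
Iterate \eqref{E:step} from time $\lceil0.35J\rceil$ to time $j_1=\lceil0.95J\rceil$, using \eqref{E:unfold} and \eqref{E:moments}. Since $4/7<0.6$ and $19/42<0.475$, we get $\E f_{j_1}\ll P^{O(\eps)}$.

For $j_1\le j\le J$, the second part of Lemma~\ref{L:critical} gives $\Prob(z_j\ge q^{4r})\ll q^{-(4+c)r}$. Hence $\E z_j\ll1$ and $\E(z_j-R)_+\ll R^{-c}$. Iterating \eqref{E:step} again shows that $\E f_j\ll1$ for $0.99J\le j\le J$.

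Finally, put $\Delta_j(R)=\E\bigl(f_j-R(1+f_j^\ex)\bigr)_+$. We have $f_j^\ex\ll f_{j+1}^\ex$. So \eqref{E:step} gives, for a constant $C_1\ge1$,
\[
\Delta_{j+1}(C_1R)\le\tfrac12\Delta_j(R)+O(R^{-c})\qquad(R\ge1,\ 0.99J\le j<J).
\]
Start at $j=J-i$ with $R=2^i$, where $i\le0.01J$. We obtain $\Delta_J((2C_1)^i)\ll2^{-ci}$. As $\Delta_J$ is decreasing, the proposition follows.
\end{proof}

\section{Extra invariance}\label{S:invariance}

Let $G[m]=\exp(q^m\fg(\Z_q))\subset G(k_\fq)$ and $L[m]=L(k_\fq)\cap G[m]$.

\begin{proposition}\label{P:invariance}
Fix $l,m_0\ge1$. Let $\Phi$ be a function on $[G]$, invariant under $G[m_0]$ and under the principal congruence subgroup of level $\fb$ away from $\fq$. Suppose that $|\Phi|\le1$ and that $\Phi$ is $1$-Lipschitz under right translation by $G(k_\infty)$. Then there is $i\in\{1,2\}$ such that
\[
\mu_t(\Phi(\,\cdot\,y))=\mu_t(\Phi)+O\bigl((\Nm\fb)^AP^{-c}\bigr)\qquad\text{for all }y\in q^{-l}\fn_i(\Z_q).
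\]
\end{proposition}

\begin{proof}
We may assume that $\Nm\fb$ is at most a small power of $P$. Let $m=m_0+l+4$. Put $\Phi_0=\Phi(\,\cdot\,\tau(q^{m+l}))$ and $\mu=\mu_{t'}$, where $t'=tq^{-m-l}$ with $q\in k_\fq^\times$. We must show that $\mu(\Phi_0)$ changes little under translation by $q^m\fn_i(\Z_q)$. The function $\Phi_0$ is invariant under $G[2m]$ and under $\exp(q^m(\fm\oplus\bar\fn)(\Z_q))$. Its translates by $G(\Z_q)$ form a set $\mathcal X$ of bounded size. For $g\in G(\Z_q)$ put
\[
d(g)=\max_{\Phi'\in\mathcal X}\bigl|\mu(\Phi'(\,\cdot\,g))-\mu(\Phi')\bigr|.
\]
This is subadditive, and it vanishes on $L(\Z_q)$ and on $G[2m]$. Write $\fg=\operatorname{Lie}L\oplus\ft\oplus\fr$ with $\fr$ stable under $H$. Choose $m'$ so that $q^{m'}$ is a small power of $P$.

\medskip
\emph{Step 1: Most points are generic.} We have
\[
L^2([\SL_2\ltimes\mathbb G_a^2])=L^2([\SL_2])\oplus L^2(N_2(k)\backslash\SL_2(\A)),
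\]
where $N_2$ is the upper unipotent subgroup. The second summand is tempered. The complement of the constants in the first has a spectral gap at $\fq$ \cite{GJ}. Let $n(s)\in H(k_\fq)$ be one of the four one-parameter subgroups that are upper or lower unipotent with entry $s$ in each factor. By \cite{CHH}, the matrix coefficients of $n(s)$ on unit vectors of fixed level at $\fq$ in $L^2_0([L])$ are $O(|s|^{-c})$. Since $H$ commutes with $\tau$, this bound applies to $\mu$ uniformly in $t$.

Let $\mathcal M(x)$ be the supremum of the differences between $\mu(\Phi')$ and the mean of $\Phi'(xn(s))$ over $s\in s_0(1+q^{2m}\Z_q)$. The supremum is over $\Phi'\in\mathcal X$, the four subgroups, and all $|s_0|\ge q^{m'/4-1}$. There are boundedly many such balls of each radius, so summing their variances gives $\mu(\mathcal M)\ll P^{-c}$.

\medskip
\emph{Step 2: Two nearby generic points.} Call $x\in[L]\tau(t')$ \emph{good} if $f(x)\ll1$ and the mean of $\mathcal M$ over $xL[m']$ is $O(P^{-c})$. By Proposition~\ref{P:tail}, with suitable constants the good points have measure at least $1/2$. Let $\mathcal B$ be the product of the ball of radius $q^{-m'}$ in $G(k_\infty)$, the group $G[m']$, and the level $\fb$ subgroup. The good points are covered by $O((q^{m'}\Nm\fb)^A)$ sets $x_0\mathcal B$, so one of these contains good points of total measure at least $1/P$. On the other hand, any translate of a fixed compact subset of $L(\A)$ has $\mu$-measure $O(P^{-4})$. So there are good points $x,x'\in L(\A)\tau(t')$ with
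\[
x'=\zeta xg,\qquad g\in\mathcal B^{-1}\mathcal B,\qquad\zeta\in G(k)\setminus L(k).
\]
Let $L^+=L\,\tau(\mathbb G_m)$. If $g_\fq\in L^+$, then $\zeta\in L^+(k)$. Its image in $L^+/L\simeq\mathbb G_m$ would be a unit close to $1$ at every infinite place, hence equal to $1$. So $g_\fq\notin L^+$.

For each $\lambda\in L[m']$ there is a unique $\lambda'\in L[m']$ with $\lambda^{-1}g_\fq\lambda'\in\exp(q^{m'}(\ft\oplus\fr)(\Z_q))$. Conversely $\lambda'$ determines $\lambda$, and both statements hold modulo every $G[j]$. So $\lambda\mapsto\lambda'$ preserves Haar measure. Replacing $x,x'$ by suitable $x\lambda,x'\lambda'$, we may assume that $\mathcal M(x)$ and $\mathcal M(x')$ are $O(P^{-c})$, and that $g_\fq=\exp w$ with $w\in q^{m'}(\ft\oplus\fr)(\Z_q)$ and $w\notin\ft$.

\medskip
\emph{Step 3: Shearing.} The four subgroups generate $H$, and $\fg^H=\ft$. So for one of them,
\[
\Ad(n(-s))w-w=w_1s+\dots+w_4s^4\ne0,\qquad w_i\in q^{m'}\fr(\Z_q).
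\]
Take the largest $j$ with $\max_i\|w_i\|q^{ij}\le q^{-1}$; then $j\ge m'/4-1$. For some $s_0$ with $|s_0|=q^j$, the value $w^*$ of this polynomial satisfies $q^{-4}\le\|w^*\|\le q^{-1}$. For $s\in s_0(1+q^{2m}\Z_q)$ and $\Phi'\in\mathcal X$,
\[
\Phi'(x'n(s))=\Phi'(xn(s)\exp w^*)+O(q^{-m'}).
\]
Averaging over $s$ gives $d(\exp w^*)\ll P^{-c}$.

\medskip
\emph{Step 4: Generation.} The group $G(\Z_q)/G[2m]$ has bounded order. So $d\ll P^{-c}$ on the subgroup generated by $\exp w^*$ and $L(\Z_q)$. Let $\mathfrak d$ be the intersection of this subgroup with $G[m]/G[2m]=\fg(\Z/q^m)$. It contains $\operatorname{Lie}L$ and a primitive element of $\fr$. It is stable under $H(\Z_q)$ and under brackets with $U(\Z_q)$. By Lemma~\ref{L:U}(c,d), at most two such brackets produce an element whose $\fn$-component is primitive modulo $U$. The modules $\fn_1,\fn_2$ are irreducible modulo $q$, with different central characters. So the projection of $\mathfrak d$ to $\fn(\Z/q^m)$ contains one of them. The translate of $\Phi_0$ by an element of $\mathfrak d$ depends only on this projection, so we are done.
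\end{proof}

\section{Counting pairs of cubes}

Return to the archimedean idele $t$, and put
\[
I(\phi)=\int_{\cH(P)}\sum_{x\in\cV(k)}\phi(txh)\,dh.
\]

\begin{theorem}\label{T:count}
For each test function, $I(\phi)=P^4\int_{\cV(\A)}\phi+O(\cN^AP^{4-c})$.
\end{theorem}

\begin{proof}
We suppress factors $\cN^A$ in the error terms. Integrating \eqref{E:Fourier} over $[U]$ gives
\[
\int\theta\,d\mu_t'=P^{-4}I(\phi)+\int_{\cH(P)}\theta_N(h\tau(t))\,dh.
\]
By \eqref{E:exponents}, $\theta_N(h\tau(t))$ is a linear combination of $P^{-4}$, $P^{-2}$, and $P^{-2}\log P$. The coefficients are bounded by the values at $t\asymp1$, and so by \eqref{E:start}. The last integral is therefore $O(P^{-1/2})$.

Let $Q$ be a small power of $P$. The \emph{major arcs} are the points $h\tau(t)y$ with $h$ in a fundamental domain inside a Siegel set, $T_-\ge1/Q$, $y\in U(\A)$, and $\langle y\rangle\le Q$. These points are distinct modulo $L(k)$, since conjugation by $h\tau(t)$ takes a nonzero element of $U(k)$ to one of norm $\gg P/Q$. On them $d\mu_t=P^{-4}\,dh\,dy$. By Lemma~\ref{L:major}, they contribute
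\[
\int_{\cV(\A)}\phi+O(Q^{-1/2}+Q^A/P).
\]

Let $\mathcal R$ be the rest of the support of $\mu_t'$. Then $\mu_t(\mathcal R)=1-O(P^{-c})$. By \eqref{E:unfold}, $\int_{\mathcal R}f^\ex\,d\mu_t\ll Q^{-1/2}$. So Proposition~\ref{P:tail} gives
\begin{equation}\label{E:minor}
\int_{\mathcal R}f\cdot\mathbf 1[f\ge R]\,d\mu_t\ll R^{-c}\qquad(1\le R\le Q^{1/4}).
\end{equation}
Let $\Phi=\theta\cdot\chi(f/R)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. By \eqref{E:minor},
\[
\int_{\mathcal R}\theta\,d\mu_t=\mu_t(\Phi)+O(R^{-c}+RP^{-c}).
\]
The size and Lipschitz constant of $\Phi$ are $O(R)$. Its level is fixed at $\fq$ and has norm $O(\cN^A)$. By Proposition~\ref{P:invariance}, we may replace $\Phi$ by its average $\Phi^\flat$ over one of the groups $q^{-l}\fn_i(\Z_q)$, at a cost $O(RP^{-c})$. That average kills $\theta$, by Proposition~\ref{P:theta}. So $\Phi^\flat$ is $O(f)$ and is supported where $f\asymp R$. Using \eqref{E:minor} once more, $\mu_t(\Phi^\flat)\ll R^{-c}+RP^{-c}$. Take $R$ to be a small power of $P$.
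\end{proof}

\section{The average order of the Selmer group}\label{S:average}

We now prove Theorem~\ref{T:Selmer}. Splitting $\sF$ into boundedly many parts, we may assume that $F\otimes k_v$ is prescribed for every $v\in S$, and that $\fa$ is prime to $S$. Each $F$ is $k(\sqrt D)$ for a squarefree $D\in\cO_S$, unique up to $\cO_S^{\times2}$. The norm of its discriminant is a constant times $|D|_S=\prod_{v\in S}|D|_v$.

Fix a smooth $w_0\ge0$ on $k_S^\times$ whose translates by $\cO_S^{\times2}$ sum to $1$, and whose support is compact over each compact range of $|D|_S$. Let $0\le W\le1$ be smooth and supported in $[\frac14,2]$. Put $w(D)=w_0(D)W(|D|_S)$ on the prescribed square class of $k_S^\times$, and $w=0$ elsewhere.

The group $H(k_S)$ acts properly on the part of $\cV(k_S)$ where $D$ is invertible. So we can choose $\phi_S\ge0$, equal to $W(|D|_S)$ times a fixed function in $C_c^\infty(\Omega^\circ(k_S))$ supported where $D$ is invertible, such that
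\[
\prod_{v\notin S}\vol H(\cO_v)\cdot\int_{H(k_S)}\phi_S(x_{D,\beta}h)\,dh=w(D)\prod_{v\in S}\mathbf 1[\beta_v\in\cL_v].
\]
For a squarefree ideal $\ff$ of $\cO_S$, let $\phi^\ff$ be the test function whose factors $\lambda_v$ impose two conditions: that $\ff^2\mid D$, and that at each $v\mid\fa$ we have $v(D)\le1$ with $D$ in the prescribed square class. Then $\phi^{\rm sf}=\sum_\ff\mu(\ff)\phi^\ff$ restricts to squarefree $D$. Let $\sum_D'$ denote the sum over squarefree $D\in\cO_S$ satisfying the conditions at $\fa$.

\subsection{The cusp}

\begin{lemma}\label{L:cusp}
We have $I(\phi^{\rm sf})=\sum_D'w(t^4D)\bigl(\#\Sel(B_D)-1\bigr)+O(P^{4-c})$.
\end{lemma}

\begin{proof}
For large $P$, each $E=k[\sqrt D]$ that occurs is ramified outside $S$, so it is a field and $B_D(k)=0$. By Lemmas \ref{L:orbits} and~\ref{L:local}, integrating over all of $[H]$ would give $\sum_D'w(t^4D)\#\Sel(B_D)$, with each pair $(D,\beta)$ contributing at most $1$. We show that trivial classes contribute only outside $\cH(P)$, and that $O(P^{4-c})$ other pairs contribute there.

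Let $x=x_{D,\beta}$, and suppose that $\phi^{\rm sf}(txh)\ne0$. For $\xi,\eta\in E$ put
\[
A=\Nm\xi,\quad a=\im(\xi^2\bar\eta),\quad b=\im(\beta\xi\eta^2),\quad e=\im(\beta\xi^3\eta),\quad y+z\sqrt D=\beta\xi^5.
\]
(In this proof $A$ is not a constant.) The vector $\xi^2$ is determined by $\det(\cdot,\xi^2)=x_1(\xi,\cdot,\xi)$. So $A,a,b,e,z$ are $H$-invariant polynomials in $(x,\xi,\eta)$. They satisfy
\[
y^2-A^5=Dz^2,\qquad bz=e^2-Aa^2.
\]
Over each completion, $A$ and $z$ have no common zero $\xi\ne0$. By compactness, for $v\in S$,
\begin{equation}\label{E:Az}
\|h_1^{-1}\xi\|_v\asymp\max\bigl(|t^2A|_v^{1/2},|t^3z|_v^{1/5}\bigr).
\end{equation}
If $\beta=1$, then $h_v\in H(\cO_v)$ for $v\notin S$. Taking $\xi=1$ gives $T_1\ll1/P$, so $h\notin\cH(P)$.

Now let $\beta$ be nontrivial. The map $x\mapsto\bigl(x_2(\bar\eta,\xi,\xi'),x_1(\bar\eta,\xi,\bar\eta')\bigr)$ preserves $\cV$, $D$, integrality, and the trivial orbit, and it exchanges $T_1$ and $T_2$. So we may assume $T_1\le T_2$. Restrict both to dyadic ranges. Choose $\xi,\eta$ attaining $T_1,T_2$. Scale them so that the local norms of $h_1^{-1}\xi$ and $h_2^{-1}\eta$ are $1$ outside $S$, comparable to $1$ at the finite places of $S$, and balanced at infinity.

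Say that an element of a fixed fractional ideal has \emph{size} $Y$ if all its conjugates are $O(Y^{1/[k:\Q]})$. There are $O(Y)$ such nonzero elements. The sizes of $D,A,a,b,e,z$ are
\[
P^4,\quad P^2T_1^2,\quad PT_1^2T_2,\quad PT_1T_2^2,\quad P^2T_1^3T_2,\quad P^3T_1^5.
\]
As $A\ne0$, we have $T_1\gg1/P$. The quotient of $y+z\sqrt D$ by its conjugate represents $\beta^2$. So $z\ne0$, and $(A,y,z)$ determines $D$ and the class of $\beta$.

First we count the pairs $(A,z)$. If $b\ne0$, then $(A,a,e)$ determines $z$ up to $P^{o(1)}$ choices, by the divisor bound. If $b=0$, then $a\ne0$, since $a=b=0$ would make $\xi^2$ proportional to $\eta$ and force $z=0$. In that case $A$ is a square, which leaves $O(P^4T_1^6)$ pairs. In all, the number of pairs is at most
\[
P^{2+o(1)}T_1^2(1+PT_1^2T_2)(1+P^2T_1^3T_2)+O(P^4T_1^6)\le P^{o(1)}(P^4T_1^2+P^5T_1^7T_2^2).
\]

Next fix $(A,z)$. At $v\notin S$, the proof of Lemma~\ref{L:local} shows that $\beta\xi^5$ is a unit times the fifth power of a primitive element of $\cO_E$. So if $v$ divides both $A$ and $z$, then $v$ ramifies in $E$, $v(z)=2$, and $v(y)\ge3$. Let $\mathfrak c$ be the product of these primes. At finite $v\in S$, \eqref{E:Az} bounds $\min(v(A),v(z))$. Hence the equation $y^2-A^5=Dz^2$ confines $y$ to $P^{o(1)}$ classes modulo $z^2\mathfrak c^{-1}$.

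At each infinite place, $y$ is within $|D|^{1/2}|z|$ of a square root of $A^5$. So $y$ lies in $O(1)$ boxes of volume $O(P^2|\Nm z|)$, and it has at most $P^{o(1)}(1+P^2\Nm\mathfrak c/|\Nm z|)$ values. Since $\mathfrak c^2\mid z$, the sum of $\Nm\mathfrak c/|\Nm z|$ over $z$ is at most $P^{o(1)}$. Thus the number of triples $(A,y,z)$ is also at most $P^{o(1)}(P^4T_1^2+P^5T_1^7T_2^2)$. Outside $\cH(P)$ this is at most $P^{4-\eps+o(1)}$. Sum over the dyadic ranges.
\end{proof}

\subsection{End of proof}
Since $\phi^{\rm sf}\le\phi^{(1)}$, Theorem~\ref{T:count} and Lemma~\ref{L:cusp} with $\fa=(1)$ give a first bound: the sum of $\#\Sel(B_D)$ over the square classes of squarefree $D$ with $|D|_S\le Y$ is $O(Y)$. Dropping the local conditions at $S$ costs only a bounded factor.

Write a general $D$ as $(D)=(D_0)\mathfrak e^2$, with $D_0$ squarefree and in the same square class. By Lemma~\ref{L:local}, the classes $\beta$ counted by $I(\phi^\ff)$ are unramified outside $S$ and $\mathfrak e$. Each prime of $\mathfrak e$ multiplies their number by at most $25$. Hence
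\[
I(\phi^\ff)\ll\sum_{\mathfrak e:\,\ff\mid\mathfrak e}\frac{P^4}{(\Nm\mathfrak e)^2}\prod_{v\mid\mathfrak e}25\max O_v\ll P^4(\Nm\ff)^{-3/2}.
\]
Here the maximum is over $D,\beta$ with $\lfloor v(D)/2\rfloor=v(\mathfrak e)$, and we used that Lemma~\ref{L:local} makes the local sum over $v(\mathfrak e)\ge1$ of size $O(q_v^{-2})$. Likewise \eqref{E:mass} gives $\int_{\cV(\A)}\phi^\ff\ll(\Nm\ff)^{-3/2}$. Use these bounds when $\Nm\ff$ exceeds a small power of $P$, and Theorem~\ref{T:count} otherwise. With $\cN=(1+\|W\|_{C^r})\Nm\fa$, we get
\[
I(\phi^{\rm sf})=P^4\int_{\cV(\A)}\phi^{\rm sf}+O(\cN^AP^{4-c}).
\]

For $v\notin S$, let $\mathscr D_v\subset\cO_v$ be the set of allowed values of $D$. The unramified subgroup has order $\#B_D(k_v)$, so \eqref{E:mass} and Lemma~\ref{L:local} give
\[
\int_{\cV(\A)}\phi^{\rm sf}=\kappa\int_{k_S}w\cdot\prod_{v\notin S}\vol\mathscr D_v.
\]
Poisson summation and the elementary squarefree sieve give
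\[
\sideset{}{'}\sum_Dw(t^4D)=P^4\int_{k_S}w\cdot\prod_{v\notin S}\vol\mathscr D_v+O(\cN^AP^{4-c}).
\]
Combining these three formulas with Lemma~\ref{L:cusp}, we obtain
\[
\sum_{F\in\sF}W(|D|_S/P^4)\bigl(\#\Sel(B_F)-1-\kappa\bigr)\ll\cN^AP^{4-c}.
\]

Finally, squeeze the indicator function of $[\frac12,1)$ between two functions $W$ that differ on a set of length $O(\Delta)$ and have $\|W\|_{C^r}\ll\Delta^{-r}$. Since $\#\Sel(B_F)\ge0$, the sharp sum has error $O(\Delta P^4+(\Nm\fa/\Delta)^AP^{4-c})$. Take $\Delta$ to be a small negative power of $P$, and sum over dyadic ranges. This proves Theorem~\ref{T:Selmer}, and with it Theorems \ref{T:main} and~\ref{T:Q} and Corollary~\ref{C:prime}.\qed

\end{document}
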